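# Stability and stabilizability under arbitrary switching are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether a continuous-time linear system that switches arbitrarily between two rational matrices is stable. No algorithm decides whether a discrete-time switched linear system with two modes and one input can be stabilized by feedback. Both statements hold in a fixed dimension, so neither property has an effective finite characterization by matrix inequalities. On the positive side, we prove the conjecture that the De Bruijn hierarchy of linear matrix inequalities is complete for stabilizability, and we give a universal convergence rate for it.

## 1. Problems and results

Consider the systems on $\mathbb R^n$

$$\dot x(t)=A_{\sigma(t)}x(t),\tag{1}$$

$$x_{k+1}=A_{\sigma_k}x_k+B_{\sigma_k}u_k.\tag{2}$$

The signal $\sigma$ is arbitrary, with values in $\{1,\dots,M\}$. In (1) it switches finitely often on bounded intervals.

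System (1) is *stable* if there are $C,\alpha>0$ with $|x(t)|\le Ce^{-\alpha t}|x(0)|$ for all solutions.

For (2), let $\gamma_*$ be the infimum of the $\gamma>0$ for which some static feedback and some $C$ ensure $|x_k|\le C\gamma^k|x_0|$ for all $x_0$ and $\sigma$. The system is *stabilizable* if $\gamma_*<1$. The feedback may be nonlinear, and is either *mode-independent*, $u_k=\Phi(x_k)$, or *mode-dependent*, $u_k=\Phi_{\sigma_k}(x_k)$. More generally, a *causal controller* chooses $u_k$ as any function of $x_0,\sigma_0,\dots,\sigma_{k-1}$, and also of $\sigma_k$ in the mode-dependent case.

### Previous results

Characterizing the stability of (1) is the first of the basic problems listed by Liberzon and Morse [16]. Explicit criteria are known in the plane [8]. In any dimension, stability is equivalent to the existence of a common homogeneous polynomial Lyapunov function [17, 18]. For methods that work up to a prescribed accuracy, see [20].

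For (2), Della Rossa, Alves Lima, Jungers and Jungers [9] gave sufficient linear matrix inequalities (LMIs) indexed by De Bruijn graphs, and conjectured that they are also necessary. Such inequalities describe stabilization by time-invariant linear controllers with finite memory of the modes [15]. Alves Lima, Della Rossa and Girard [2] proved necessity for a different hierarchy, indexed by *feedback trees*. They left the De Bruijn conjecture open and gave no bound, computable from the matrices, on the order needed. They later showed that causal controllers stabilize no more systems than static ones [3].

To my knowledge, the best previous lower bound for either decision problem was NP-hardness [11, 23]. Undecidability of stability is known for nonlinear systems, including saturated systems [5] and polynomial vector fields [14, 21]. For switched linear systems, Blondel and Tsitsiklis [7] proved that boundedness of matrix products, and the non-strict inequality "joint spectral radius $\le1$", are undecidable. In their reduction a halting computation creates growth. Stability and stabilizability are semidecidable, so here a halting computation must instead make *every* trajectory decay.

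### New results

Below, $\mathcal M$ is a Turing machine, "halts" means "halts on the empty input", and "fixed" means independent of $\mathcal M$.

**Theorem 1.** There are a fixed $n$ and an algorithm that, given $\mathcal M$, outputs $A_1,A_2\in\mathbb Q^{n\times n}$ such that:

- if $\mathcal M$ halts, then (1) is stable;
- otherwise, some solution of (1) does not tend to zero.

In both cases the transition matrices are uniformly bounded. Stability of (1) for pairs of rational $n\times n$ matrices is $\Sigma^0_1$-complete, and hence undecidable.

**Theorem 2.** There are a fixed $n$, a fixed $b\in\mathbb Q^n$ and an algorithm that, given $\mathcal M$, outputs $A_1,A_2\in\mathbb Q^{n\times n}$ such that the single-input system $x_{k+1}=A_{\sigma_k}x_k+bu_k$ satisfies:

- if $\mathcal M$ halts, it is stabilizable by static mode-independent feedback;
- otherwise, there is an initial state that no causal controller, even a mode-dependent one, steers to zero for all $\sigma$.

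Both versions of stabilizability are $\Sigma^0_1$-complete on this class.

To state the positive result, consider a graph with edges labelled by modes. Its *LMIs at rate $\gamma$* ask for symmetric matrices $Q_s$ and matrices $Y_s$ such that

$$\begin{pmatrix}\gamma^2Q_{s'}&A_iQ_s+B_iY_s\\(A_iQ_s+B_iY_s)^\top&Q_s\end{pmatrix}\succ0\qquad\text{for every edge }s\xrightarrow{i}s'.\tag{3}$$

In the mode-dependent version, $Y_s$ may also depend on $i$. We use two graphs of order $T$.

- The *feedback tree* has as nodes the words of length at most $T$. Its edges are $w\xrightarrow{i}wi$ if $|w|<T$, and $w\xrightarrow{i}\varnothing$ if $|w|=T$.
- The *De Bruijn graph* has as nodes the words of length $T$. Its $i$-edge from $w$ leads to the last $T$ letters of $wi$.

Let $\gamma_T^{\rm FT}$ and $\gamma_T^{\rm DB}$ be the infima of the feasible rates.

**Theorem 3.** In both versions, for every system (2) and every $T\ge0$,

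$$\gamma_*\le\gamma_T^{\rm DB}\le\gamma_T^{\rm FT}\le n^{1/(2T+2)}\gamma_*.$$

The last constant is optimal for all $n$ and $T$.

This proves the conjecture of [9]. In particular, every stabilizable system is stabilized by a time-invariant linear controller with finite memory of the modes. For fixed $M$ and $\varepsilon$, LMIs of polynomial size determine $\gamma_*$ within a factor $1+\varepsilon$. Nevertheless, no effective stopping rule exists.

**Corollary 4.** No algorithm converts rational data for (1) or (2) into a first-order sentence over the real field that is equivalent to stability or stabilizability, respectively. This excludes all finite systems of linear or polynomial matrix inequalities. In particular, no computable function of the data bounds the Lyapunov degree needed for a stable system (1), or the order $T$ needed for a stabilizable system (2).

This follows from Theorems 1 and 2, since such sentences are decidable by Tarski's theorem.

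The dimensions in Theorems 1 and 2 are very large and have not been optimized. Decidability of "joint spectral radius $<1$", which is problem (2) without inputs, is **not** settled here.

## 2. Proof of Theorem 1

We encode a machine in a polynomial relation, the relation in one scalar differential equation, and the equation in two matrices.

### 2.1 A polynomial relation

For a polynomial $F(x,x',s)$ with $x,x'\in\mathbb R^d$ and $s\in\mathbb R^\ell$, a *chain* is a real sequence $(x^j,s^j)_{j\ge0}$ with $F(x^j,x^{j+1},s^j)=0$ for all $j$.

**Lemma 5.** There are fixed $d,\ell$ and an algorithm that, given $\mathcal M$ and a rational $\rho>0$, outputs a rational polynomial $F$ of uniformly bounded degree such that:

1. if $\mathcal M$ halts, there is no chain;
2. otherwise, there is a chain with $|x^j|,|s^j|\le\rho$ for all $j$;
3. $F(x,x',s)=0$ forces the last coordinates of $x$ and $x'$ to vanish.

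*Proof.* We use Hooper's theorem [12]: from $\mathcal M$ one can compute a machine $\mathcal M'$ that has an infinite run from *some* configuration if and only if $\mathcal M$ does not halt. A configuration consists of an arbitrary state and an arbitrary two-way infinite tape.

*Step 1: planar rules.* This encoding is standard [5, 19]. Let the states of $\mathcal M'$ be nonnegative integers and its symbols be $0,\dots,h-1$. Write the tape as two infinite words, read outward from the head. Each step applies one of finitely many rules

$$(q,a\omega_1,b\omega_2)\mapsto(q',\alpha\omega_1,\beta\omega_2),$$

where $a,b$ are symbols and $|\alpha|+|\beta|=2$. Put $\phi_a(\tau)=(2a+\tau)/(2h)$, and extend this to words by composition. Say that the rule moves

$$(2q+\phi_a(\tau_1),\phi_b(\tau_2))\quad\text{to}\quad(2q'+\phi_\alpha(\tau_1),\phi_\beta(\tau_2)),\qquad\tau\in[0,1]^2.$$

The intervals $\phi_a([0,1])$ are disjoint subsets of $[0,1]$. Give each $\tau\in[0,1]$ an address: the longest word all of whose finite prefixes $\omega$ satisfy $\tau\in\phi_\omega([0,1])$, padded with zeros if it is finite. The address of $\phi_a(\tau)$ is $a$ followed by the address of $\tau$. So an infinite sequence of moves gives an infinite run. Conversely, representing infinite words by nested intervals turns an infinite run into an infinite sequence of moves.

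Each rule is described by some $\nu\in\mathbb N^8$: it moves $p$ to $p'$ when, for some $\tau\in[0,1]^2$,

$$4h^2p_i=\nu_i+\nu_{i+2}\tau_i,\qquad4h^2p_i'=\nu_{i+4}+\nu_{i+6}\tau_i\qquad(i=1,2).\tag{4}$$

*Step 2: a fixed format.* Let $\mathcal T\subseteq\{0,\dots,H-1\}^8$ be the set of rules. Following Gödel, put

$$m(\nu)=1+(H^8)!\Big(1+\sum_{i=1}^8\nu_iH^{i-1}\Big),\qquad\Pi=\prod_{\nu\in\mathcal T}m(\nu).$$

For $\nu\in\{0,\dots,H-1\}^8$, the integers $m(\nu)>1$ are pairwise coprime. Hence $\nu\in\mathcal T$ if and only if $m(\nu)$ divides $\Pi$.

Take states $x=(p,c,0)\in\mathbb R^2\times\mathbb R^9\times\{0\}$ and allow two kinds of transitions:

- *Decrement:* for some $i$, we have $p'=p$, $c'=c-e_i$ and $c_i'\ge0$.
- *Move:* we have $c=0$ and $c'=(\nu,z)$ with $\nu\in[0,H-1]^8$ and $m(\nu)z=\Pi$, and (4) holds for some $\tau\in[0,1]^2$.

An infinite sequence of transitions contains infinitely many moves. Each vector $(\nu,z)$ loaded by a move is later reduced to zero by unit decrements. It is therefore integral, and so $\nu\in\mathcal T$. Thus an infinite sequence exists exactly when $\mathcal M$ does not halt, and in that case there is one with a computable bound.

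Replace each inequality $f\ge0$ by $f=s_i^2$, with a new variable $s_i$, and include $\tau$ among the variables $s$. For each of the ten alternatives, sum the squares of its equations, including the equations in item 3. Let $F$ be the product of these sums. The number of variables and the degree are bounded independently of $\mathcal M$. Rescaling all variables gives item 2. ∎

### 2.2 A scalar differential equation

Write $Jy=(y,y',\dots,y^{(k-1)})$.

**Lemma 6.** There are fixed integers $k,\Delta,\Lambda\ge1$ and an algorithm that, given $\mathcal M$, outputs a rational polynomial $P\ge0$ on $\mathbb R^k$, of degree at most $\Delta$, such that:

1. if $\mathcal M$ halts, no $y\in C^{k-1}(\mathbb R)$ with $Jy$ bounded satisfies $P(Jy)\equiv0$;
2. otherwise, some $y\in C^{k-1}[0,\infty)$ satisfies $P(Jy)\equiv0$, is polynomial on each interval $[j,j+1]$, and obeys $|(d/dt+1)^ky|\le\Lambda$ off the integers.

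We glue solutions together at high-order zeros, a device taken from the universal differential equations of Rubel and Duffin [10]. Here each piece must also perform one transition of a chain.

*Proof.* **The pieces.** With $d,\ell$ from Lemma 5, set

$$L=d+\ell,\qquad D=2L+4,\qquad N=D+1,\qquad k=d+D+1.$$

For $\theta=(\theta_0,\dots,\theta_{L-1})=(a,s)\in\mathbb R^d\times\mathbb R^\ell$, define

$$q_\theta(t)=t^{L+1}+\sum_{j=0}^{L-1}\theta_jt^j,\qquad g_\theta(t)=t(t-1)\big(1+q_\theta(t)^2\big).$$

The only real zeros of $g_\theta$ are $0$ and $1$, and

$$g_\theta(t)=t^D-t^{D-1}+\text{terms of lower degree}.\tag{5}$$

Since $N$ is odd, the rational number $c=-\int_0^1g_0^N\,dt$ is positive.

Write $J_0y=(y,\dots,y^{(d-1)})$. Integrate $c+g_0^N$ successively $d$ times, each time choosing the antiderivative of mean zero on $[0,1]$. This gives a rational polynomial $y_*$ with $J_0y_*(0)=J_0y_*(1)$. Call this common value $x_*$.

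Define the polynomial $y_{x,\theta}$ and its exit value $E(x,\theta)$ by

$$y_{x,\theta}^{(d)}=c+g_\theta^N,\qquad J_0y_{x,\theta}(0)=x_*+x,\qquad J_0y_{x,\theta}(1)=x_*+E(x,\theta).$$

Then $E$ is a rational polynomial map with $E(0,0)=0$. By Taylor's formula, $\partial E/\partial a$ at the origin has entries

$$\int_0^1\frac{(1-t)^{d-1-i}}{(d-1-i)!}\,t^j\,\omega(t)\,dt\quad(0\le i,j<d),\qquad\omega=2Ng_0^{N-1}\,t(t-1)\,t^{L+1}.$$

We have $\omega<0$ on $(0,1)$. So this is the matrix of a definite bilinear form with respect to two bases of the polynomials of degree less than $d$, and it is invertible. The implicit function theorem gives a fixed rational $\rho\in(0,1]$ such that

$$|x|,|x'|,|s|\le\rho\quad\Longrightarrow\quad E(x,(a,s))=x'\ \text{ for some }|a|\le1.\tag{6}$$

Take $F$ from Lemma 5 with this $\rho$. Call $(x,\theta)$ *valid* if $F(x,E(x,\theta),s)=0$, where $\theta=(a,s)$.

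**Decoding.** For $\xi=(\xi_0,\dots,\xi_{k-1})$, put $w=\xi_d-c$. We claim that there is a fixed map $\mathcal R$, with components in the ring $\mathbb Q[\xi,1/w]$, such that

$$\mathcal R(Jy_{x,\theta}(t))=(t,x,\theta)\qquad\text{for all }x,\theta\text{ and all real }t\ne0,1.\tag{7}$$

Indeed, write $g=g_\theta$. At such a point $w=g^N\ne0$, and $w',\dots,w^{(D)}$ are coordinates of $\xi$. Differentiating $g'/g=w'/(Nw)$ repeatedly shows that $r_j=g^{(j)}/g$ is a fixed rational polynomial in $w'/w,\dots,w^{(j)}/w$. Since $g^{(D)}=D!$,

$$1/g=r_D/D!,\qquad g=w\,(r_D/D!)^{N-1}.$$

So $g(t),\dots,g^{(D)}(t)$ are given by fixed elements of the ring. The following quantities are then recovered, in order, by polynomial formulas:

- $t$, because $g^{(D-1)}(t)=D!\,t-(D-1)!$ by (5);
- the coefficients of $g$, by Taylor's formula, and hence those of $q_\theta^2$;
- $\theta_{L-1},\dots,\theta_0$, because the coefficient of degree $L+1+j$ in $q_\theta^2$ is $2\theta_j$ plus a polynomial in the $\theta_i$ with $i>j$;
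- $x$, by integrating $c+g^N$ from the known value $J_0y_{x,\theta}(t)$.

This proves (7).

Now put $(t,x,\theta)=\mathcal R(\xi)$, with $\theta=(a,s)$, and define

$$P(\xi)=w^{2e}\Big(|Jy_{x,\theta}(t)-\xi|^2+F(x,E(x,\theta),s)^2\Big).$$

The fixed integer $e$ is chosen so large that $P$ is a polynomial divisible by $w$. Then $P\ge0$, and its degree is uniformly bounded. By (7),

$$P(\xi)=0\iff w=0,\ \text{ or }\ \xi=Jy_{x,\theta}(t)\text{ for some real }t\text{ and some valid }(x,\theta).\tag{8}$$

**Proof of item 2.** Take a chain bounded by $\rho$. By (6), choose $\theta^j=(a^j,s^j)$ with $|a^j|\le1$ and $E(x^j,\theta^j)=x^{j+1}$. Put $y(j+t)=y_{x^j,\theta^j}(t)$ for $0\le t\le1$.

The values of $J_0y$ match at the integers. The remaining derivatives up to order $k-1=d+D$ match too, because $g_\theta^N$ vanishes to order $D+1$ at $0$ and $1$. So $y\in C^{k-1}$, and $P(Jy)\equiv0$ by (8). The pieces belong to a fixed compact family of polynomials, which gives $\Lambda$.

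**Proof of item 1.** Suppose that $Jy$ is bounded and $P(Jy)\equiv0$ on $\mathbb R$. We construct a chain.

Let $w=y^{(d)}-c$, and let $I$ be a component of the open set $\{w\ne0\}$. The real root $g=w^{1/N}$ is of class $C^D$ on $I$. By (8), at each point of $I$ its derivatives up to order $D$ agree with those of some $g_\theta$ at some point. Hence $g^{(D)}\equiv D!$ on $I$. So $g$ is a polynomial there, determined by its derivatives at a single point. It follows that

$$y=y_{x,\theta}(\,\cdot-t_0)\quad\text{on }I$$

for a single valid pair $(x,\theta)$ and a single $t_0$. The interval $I$ is bounded because $w$ is bounded, and $w$ vanishes at its endpoints. Therefore $I=(t_0,t_0+1)$. By item 3 of Lemma 5, $y^{(d-1)}$ equals the last coordinate of $x_*$ at both endpoints.

These disjoint unit intervals form a locally finite family. On any gap in the union of their closures, $y^{(d-1)}$ increases at rate $c>0$. An unbounded gap contradicts boundedness of $Jy$. A bounded gap contradicts the equality of the values at its endpoints. So the closed intervals tile $\mathbb R$.

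By continuity of $J_0y$, consecutive valid pairs satisfy $x^{j+1}=E(x^j,\theta^j)$. They form a chain, so $\mathcal M$ does not halt. ∎

### 2.3 Two matrices

Let $H$ be the companion matrix of $(z+1)^k$. With $\xi=Jy$, the equation $(d/dt+1)^ky=\Lambda\lambda$ becomes

$$\dot\xi=H\xi+\lambda\,(0,\dots,0,\Lambda)^\top.\tag{9}$$

We allow any measurable $\lambda(t)\in[-1,1]$. Since $H$ is Hurwitz, all solutions starting at zero remain in a fixed closed ball $\mathcal B$.

We use Carleman linearization, which is finite and exact for (9). Let $v(\xi)$ be the vector of all monomials of degrees $1,\dots,\Delta$. Along solutions of (9),

$$\frac d{dt}v(\xi)=(G_0+\lambda G_1)v(\xi)+\lambda\beta,$$

with fixed integer arrays $G_0,G_1,\beta$. Order the monomials by degree. Then $G_0$ is block diagonal, its block of degree $j$ has the single eigenvalue $-j$, and $G_1$ is strictly block lower triangular. Make each block of $G_0$ lower triangular, and then rescale the basis so that all off-diagonal entries of $G_0$ and $G_1$ are small. This gives a fixed inner product, with norm $\|\cdot\|$, such that

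$$\langle z,(G_0+\lambda G_1)z\rangle\le-\tfrac12\|z\|^2\qquad(|\lambda|\le1).\tag{10}$$

Multiply $P$ by a positive rational so that its coefficients have modulus at most one, and write $P(\xi)=p_0+p^\top v(\xi)$. There is a fixed integer $C\ge1$ such that $|p^\top z|\le C\|z\|$ for all $z$, and such that $\|v(\xi)\|\le C$ and $P(\xi)\le C$ on $\mathcal B$. Put $\varepsilon=1/(12C^2)$ and

$$A(\lambda)=\begin{pmatrix}-\varepsilon p_0&-\varepsilon p^\top\\\lambda\beta&G_0+\lambda G_1\end{pmatrix},\qquad A_1=A(-1),\qquad A_2=A(1).$$

**An estimate for all solutions.** Let $X=(m,\eta)$, with $m$ scalar, solve $\dot X=A(\lambda(t))X$. Let $\xi$ solve (9) with the same $\lambda$ and with $\xi(0)=0$. Put

$$a=P(\xi)\in[0,C],\qquad z=\eta-m\,v(\xi),\qquad U=2C|m|+\|z\|.$$

Then $C|m|+\|\eta\|\le U\le3C|m|+\|\eta\|$, so $U$ is uniformly comparable to $|X|$. Direct substitution gives

$$\dot m=-\varepsilon(am+p^\top z),\qquad\dot z=(G_0+\lambda G_1)z-\dot m\,v(\xi).$$

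Using (10), we get almost everywhere

$$\begin{aligned}\dot U&\le2C\varepsilon\big(-a|m|+C\|z\|\big)-\tfrac12\|z\|+C\varepsilon\big(a|m|+C\|z\|\big)\\&=-C\varepsilon a|m|-\tfrac14\|z\|\\&\le-\tfrac12\varepsilon aU.\end{aligned}$$

So, for a fixed $C_0\ge1$,

$$|X(t)|\le C_0\exp\Big(-\frac\varepsilon2\int_0^tP(\xi(\tau))\,d\tau\Big)|X(0)|.\tag{11}$$

In particular, all transition matrices have norm at most $C_0$.

**If $\mathcal M$ halts.** We claim that there are $T,\delta>0$ with $\int_t^{t+T}P(\xi)\ge\delta$ for all $t\ge0$ and all solutions of (9) starting at zero.

If not, time shifts give solutions $\xi^j:[-j,j]\to\mathcal B$ with $\int_{-j}^jP(\xi^j)\le1/j$. They are uniformly Lipschitz, so a subsequence converges locally uniformly to a bounded function $\xi$ on $\mathbb R$ with $P(\xi)\equiv0$. The equations $\dot\xi_i=\xi_{i+1}$, for $i<k-1$, pass to the limit in integral form. Thus $\xi=Jy$ for some $y\in C^{k-1}(\mathbb R)$, contradicting Lemma 6.

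The claim and (11) give uniform exponential stability.

**If $\mathcal M$ does not halt.** Take $y$ from item 2 of Lemma 6, and set $\lambda=\Lambda^{-1}(d/dt+1)^ky$. Since $P(Jy)\equiv0$, the function $X=(1,v(Jy))$ solves $\dot X=A(\lambda)X$. It satisfies $|X|\ge1$.

It remains to replace $\lambda$ by a switching signal. Let $\Phi_j$ be its transition matrix on $[j,j+1]$. Approximating $\lambda$ by step functions and applying the Lie product formula shows that $\Phi_j$ is a limit of transition matrices of (1) over unit time. Starting from $\widetilde X_0=X(0)$, choose such matrices $\widetilde\Phi_j$ successively, with

$$\widetilde X_{j+1}=\widetilde\Phi_j\widetilde X_j,\qquad|(\widetilde\Phi_j-\Phi_j)\widetilde X_j|\le2^{-j-2}/C_0.$$

Then

$$\widetilde X_j-X(j)=\sum_{i<j}\Phi_{j-1}\cdots\Phi_{i+1}(\widetilde\Phi_i-\Phi_i)\widetilde X_i$$

has norm at most $1/2$. So (1) has a solution of norm at least $1/2$ at every integer time.

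**Membership in $\Sigma^0_1$.** By [17, 18], (1) is stable if and only if some homogeneous polynomial $V$ satisfies $V(x)>0$ and $\nabla V(x)\cdot A_ix<0$ for all $x\ne0$ and all $i$. For each degree this is decidable by Tarski's theorem. Theorem 1 follows. ∎

Estimate (11) holds for every measurable $\lambda$. So Theorem 1 also applies to robust stability of $\dot x=(A+\lambda(t)A')x$ with a single time-varying parameter $|\lambda(t)|\le1$.

## 3. Proof of Theorem 3

The mode-dependent case reduces to the mode-independent one: use the input $(u^1,\dots,u^M)$ and let mode $i$ read only $u^i$. Controllers and LMIs correspond exactly. We therefore treat the mode-independent case.

Let $\gamma_c\le\gamma_*$ be the infimal rate achievable by causal controllers. We prove

$$\gamma_*\le\gamma_T^{\rm DB}\le\gamma_T^{\rm FT}\le n^{1/(2T+2)}\gamma_c.\tag{12}$$

Letting $T\to\infty$ also recovers the equality $\gamma_c=\gamma_*$ (cf. [3]).

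With $Q_s\succ0$, $K_s=Y_sQ_s^{-1}$ and $C_{s,i}=A_i+B_iK_s$, Schur complements show that (3) is equivalent to each of

$$C_{s,i}Q_sC_{s,i}^\top\prec\gamma^2Q_{s'},\qquad C_{s,i}^\top Q_{s'}^{-1}C_{s,i}\prec\gamma^2Q_s^{-1}.\tag{13}$$

**First inequality.** This is the argument of [9]. Apply $u=K_sx$, where $s$ minimizes $x^\top Q_s^{-1}x$. Every node has an outgoing edge with each label. So by (13), the minimum is multiplied by at most $\gamma^2$ at each step.

One may instead let $s$ be the word of the last $T$ modes, initialized arbitrarily. This gives a time-invariant linear controller with the same rate.

**Second inequality.** Let $(Q_w,Y_w)$ solve the feedback-tree LMIs. For $|w|=T$, let $w[j]$ be the suffix of $w$ of length $j$, and put

$$\widehat Q_w=\sum_{j=0}^TQ_{w[j]},\qquad\widehat Y_w=\sum_{j=0}^TY_{w[j]}.$$

Consider a De Bruijn edge $w\xrightarrow{i}w'$. In the feedback tree, the $i$-edges from $w[0],\dots,w[T]$ lead to $w'[1],\dots,w'[T],w'[0]$. Summing these $T+1$ instances of (3) gives (3) for $(\widehat Q,\widehat Y)$ on the De Bruijn edge.

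**Third inequality.** We combine the trajectory Gram matrices of [2] with John's theorem, which underlies the analogous bounds for systems without inputs [1, 4]. Let $\gamma>n^{1/(2T+2)}\gamma_c$. Choose $\rho>\gamma_c$ and $\delta>0$ with

$$n(1+\delta)^2\rho^{2T+2}<\gamma^{2T+2}.\tag{14}$$

A *plan* from $x$ is a family of inputs $(u_w)$ indexed by words. Its states are $x_\varnothing=x$ and $x_{wi}=A_ix_w+B_iu_w$, and its cost is $\sup_w\rho^{-|w|}|x_w|$. Let $V(x)$ be the infimal cost. It is finite because $\rho>\gamma_c$, and it is at least $|x|$. Plans can be added and scaled, so $V$ is a norm. By considering its tails, a plan of cost at most $(1+\delta)V(x)$ satisfies

$$V(x_w)\le(1+\delta)\rho^{|w|}V(x).\tag{15}$$

Now change coordinates so that the ellipsoid of least volume containing the unit ball of $V$ is the Euclidean unit ball. This preserves (15) and the feasibility of the LMIs, and $|x|\le V(x)$ holds in the new coordinates. John's theorem [13] gives finitely many vectors $x^j$ and weights $c_j>0$ with

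$$V(x^j)=|x^j|=1,\qquad\sum_jc_jx^j(x^j)^\top=I,\qquad\sum_jc_j=n.$$

From each $x^j$ choose a plan satisfying (15). Let $H_i=(A_i\ \ B_i)$, and choose $\kappa$ with $\gamma^2\kappa>\max_i\|H_i\|^2$. For $|w|\le T+1$ and $\varepsilon>0$, define

$$S_w=\begin{pmatrix}Q_w&Y_w^\top\\Y_w&R_w\end{pmatrix}=\gamma^{-2|w|}\sum_jc_j\begin{pmatrix}x_w^j\\u_w^j\end{pmatrix}\begin{pmatrix}x_w^j\\u_w^j\end{pmatrix}^{\!\top}+\varepsilon\kappa^{|w|}I.$$

Since $S_w\succ0$, we have $R_w\succeq Y_wQ_w^{-1}Y_w^\top$. Hence, for $|w|\le T$,

$$C_{w,i}Q_wC_{w,i}^\top\preceq H_iS_wH_i^\top\prec\gamma^2Q_{wi}.$$

For $|w|=T$ and small $\varepsilon$, (14) and (15) give $Q_{wi}\prec I\preceq Q_\varnothing$. So all the feedback-tree LMIs hold. This proves (12).

**Optimality.** Take zero input matrices and the modes $A=ve_j^\top$, where $v\in\{\pm1\}^n$ and $1\le j\le n$. Each has $\ell_\infty$ operator norm one and satisfies $A^2=\pm A$, so $\gamma_*=1$.

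Suppose that the feedback-tree LMIs hold at rate $\gamma$, and put $Q=Q_\varnothing$. Following one mode for $T+1$ steps from the root gives $Q_{jj}vv^\top\prec\gamma^{2T+2}Q$. Equivalently, $Q_{jj}\,v^\top Q^{-1}v<\gamma^{2T+2}$. Averaging over $j$ and $v$ yields

$$\gamma^{2T+2}>\tfrac1n\operatorname{tr}Q\,\operatorname{tr}Q^{-1}\ge n.\qquad∎$$

## 4. Proof of Theorem 2

Membership in $\Sigma^0_1$ follows from Theorem 3 and Tarski's theorem. Hardness rests on the fact that $\sum|f(w)|$ exceeds $\sum f(w)$ exactly when some term is negative. A controller will turn this excess into decay.

### 4.1 A fixed norm with an undecidable unit ball

For a word $w=i_1\cdots i_j$, write $D_w=D_{i_1}\cdots D_{i_j}$.

**Lemma 7.** There are fixed $d\le6$, $c\in\mathbb Q^d$ and $D_1,\dots,D_r\in\mathbb Q^{d\times d}$ with the following properties. The vectors $D_wc$ span $\mathbb R^d$, and $\sum_i\|D_i\|<1$. From $\mathcal M$ one can compute $p\in\mathbb Q^d$ such that $\sum_w|p^\top D_wc|$ exceeds $1$ if $\mathcal M$ halts, and equals $1$ otherwise.

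*Proof.* Apply the standard reduction to the modified Post correspondence problem [22, §5.2] to a fixed universal machine. Only the initial pair depends on the input. We obtain fixed pairs of words $(\alpha_i,\beta_i)$, $1\le i\le r$, and a pair $(\alpha,\beta)$ computable from $\mathcal M$, such that $\mathcal M$ halts if and only if $\alpha\alpha_w=\beta\beta_w$ for some word $w$. Here $\alpha_w=\alpha_{i_1}\cdots\alpha_{i_j}$, and likewise for $\beta_w$.

We use the usual quadratic encoding (cf. [6]). Read each word $\omega$ as an integer $[\omega]$, in a fixed base $q$ with nonzero digits. This map is injective. On the six-dimensional space of polynomials of degree at most two in $(a,b)$, define

$$c(a,b)=2(a-b)^2-1,\qquad(D_ig)(a,b)=\varepsilon\,g\big(q^{|\alpha_i|}a+[\alpha_i],\ q^{|\beta_i|}b+[\beta_i]\big).$$

Restrict to the span of the $D_wc$, choose a rational basis of it, and fix a rational $\varepsilon>0$ with $\sum_i\|D_i\|<1$. Let $e$ represent evaluation at $([\alpha],[\beta])$. Then

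$$f(w):=e^\top D_wc=\varepsilon^{|w|}\Big(2\big([\alpha\alpha_w]-[\beta\beta_w]\big)^2-1\Big).$$

Every $f(w)$ is nonzero, and some $f(w)$ is negative exactly when $\mathcal M$ halts. The signed sum

$$S=\sum_wf(w)=e^\top\Big(I-\sum_iD_i\Big)^{-1}c$$

is a computable rational. If $S>0$, output $p=e/S$. If $S\le0$, then $\mathcal M$ halts, and $p=2e$ works because $|f(\varnothing)|\ge1$. ∎

### 4.2 A splitting game

For $\frac12\le t\le1$, let

$$Z_t=\Big\{\sum_w\theta_wt^{|w|}D_wc:\ |\theta_w|\le1\Big\}.$$

This is the unit ball of a norm $\|\cdot\|_t$ on $\mathbb R^d$. Since $Z_{1/2}\subseteq Z_t\subseteq Z_1$, there is a fixed integer $\kappa\ge1$ with $\kappa^{-1}|x|\le\|x\|_t\le\kappa|x|$ for all such $t$.

Add a rank-one reset $D_0=cp^\top$, as in [7]. Put $m=d(r+1)$. For $y=(y_0,\dots,y_r)\in(\mathbb R^d)^{r+1}=\mathbb R^m$, put $Dy=\sum_{i=0}^rD_iy_i$.

**Lemma 8.**

1. If $\mathcal M$ halts, there is $t\in[\frac12,1)$ such that every $x$ can be written as $x=Dy$ with $\max_i\|y_i\|_t\le t\|x\|_t$.
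2. Otherwise, $\max_i\|y_i\|_1\ge\|Dy\|_1$ for every $y$.

*Proof.* Let $h_t=\sum_wt^{|w|}|p^\top D_wc|$, a continuous function of $t$. In terms of Minkowski sums,

$$Z_t=[-c,c]+t\sum_{i=1}^rD_iZ_t,\qquad D_0Z_t=h_t\,[-c,c].$$

If $h_1>1$, choose $t\in[\frac12,1)$ with $th_t\ge1$. Then $Z_t\subseteq t\sum_{i=0}^rD_iZ_t$, which is item 1. If $h_1=1$, then $Z_1=\sum_{i=0}^rD_iZ_1$, which gives item 2. ∎

Since $p\ne0$, the image of $D$ contains every $D_wc$, so $D$ is onto. Put

$$R=D^\top(DD^\top)^{-1},\qquad\Pi=I-RD.$$

Thus $\Pi$ is the orthogonal projection onto $\ker D$. Let $\pi_iy=y_i$ for $0\le i\le r$, and $\pi_i=0$ for $i>r$.

In the system $x^+=\pi_\sigma(Rx+\Pi u)$, the controller chooses any $y$ with $Dy=x$, and the switching signal then selects a component of $y$. So Lemma 8 already shows that **mode-independent stabilizability is undecidable in dimension at most six**, with fixed numbers of modes and inputs.

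### 4.3 Two modes and one input

We now transmit $y$ through a scalar input. The transmission times have distinct differences, so that a mistimed switch picks up only a small part of the message.

Put $N=6\kappa^2$, $L=2^{mN}$ and $\mathcal J=\{2,4,8,\dots,L\}$. A nonzero integer is a difference of two elements of $\mathcal J$ in at most one way. Partition $\mathcal J$ into sets $\mathcal J_1,\dots,\mathcal J_m$ of size $N$. Define $g_j=\Pi e_h/N$ for $j\in\mathcal J_h$, and $g_j=0$ for all integers $j\notin\mathcal J$. Then $Dg_j=0$ and $|g_j|\le1/N$.

The state consists of vectors $\xi_0,\dots,\xi_L,\eta_0,\dots,\eta_r\in\mathbb R^m$ and a scalar $z$. Its dimension $n$ is fixed. The dynamics are:

| | mode 1 | mode 2 |
|---|---|---|
| $\xi_0^+$ | $R\sum_i\pi_i\eta_i$ | $0$ |
| $\xi_j^+$, $1\le j\le L$ | $\xi_{j-1}+g_jz$ | $0$ |
| $\eta_0^+$ | $0$ | $\xi_L$ |
| $\eta_i^+$, $1\le i\le r$ | $0$ | $\eta_{i-1}$ |
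| $z^+$ | $u$ | $u$ |

Both state matrices are rational and nilpotent, and $b$ is a coordinate vector.

Call $k$ a *checkpoint* if $(\sigma_{k-2},\sigma_{k-1})=(2,1)$. At a checkpoint the state has the form

$$\xi_0=Rx,\qquad\xi_j=g_ju_{k-2}\ \ (j\ge1),\qquad\eta=0,\qquad z=u_{k-1}.\tag{16}$$

Call $x=D\xi_0$ its *value*. The modes up to the next checkpoint form a word $1^a2^{i+1}1$ with $a,i\ge0$. Following the two shift registers shows that the next value is $x'=\pi_i\widehat y$, where

$$\widehat y=\xi_L(k+a)=\mathbf 1_{\{a=L\}}Rx+\sum_{j=0}^ag_{j+L-a}\,u_{k+j-2}.\tag{17}$$

**If $\mathcal M$ does not halt.** Start with $\xi_0=Rx\ne0$ and all other components zero. This state has the form (16). Fix any causal controller, possibly mode-dependent.

Play $1^L$. By (17), $D\widehat y=x$ whatever the inputs are. By Lemma 8, some $i\le r$ satisfies $\|\widehat y_i\|_1\ge\|x\|_1$. Play $2^{i+1}1$, and repeat. The norms of the values never decrease, so the state does not tend to zero.

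**If $\mathcal M$ halts.** We construct a causal mode-independent controller. At a checkpoint $k$ with value $x$, choose $y$ as in item 1 of Lemma 8. For $j\in\mathcal J_h$, let $u_{k+j-2}$ be the $h$-th scalar coordinate of $y$, provided that $\sigma_k,\dots,\sigma_{k+j-3}$ all equal $1$. This condition is empty for $j=2$. All other inputs are zero. In particular, $u_{k-1}=0$ at every checkpoint.

Let

$$\mu=\max\Big(\|x\|_t,\ \frac{|u_{k-2}|}{2\kappa}\Big),$$

and let $\mu'$ be the same quantity at the next checkpoint. We show that $\mu'\le t\mu$.

Every coordinate of $y$ has modulus at most $\kappa\mu$, so the second term of $\mu'$ is at most $\mu/2$. For the first term there are two cases.

- If $a=L$, then (17) gives $\widehat y=Rx+\Pi y=y$. So $\|x'\|_t\le t\mu$.
- If $a\ne L$, a nonzero term of (17) with $j\ge1$ requires both $j$ and $j+L-a$ to lie in $\mathcal J$. There is at most one such term. Including the term $j=0$, we get $|\widehat y|\le3\kappa\mu/N$. So $\|x'\|_t\le3\kappa^2\mu/N=\mu/2$.

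Since $t\ge\frac12$, this proves $\mu'\le t\mu$.

During a run of equal modes, the input vanishes after the first $L$ steps. By nilpotency, a run of length $L+n$ makes the state zero, and the controller then keeps it at zero. Until that happens, the time to the first checkpoint and the gaps between checkpoints are uniformly bounded. Before the first checkpoint the input is zero, so the state and the first value of $\mu$ are bounded by a constant times the norm of the initial state. By (16) and the bound on the inputs, the state from each checkpoint to the next is bounded by a constant times $\mu$.

The state therefore decays uniformly exponentially. Thus $\gamma_c<1$, and (12) gives a static mode-independent stabilizing feedback. This proves Theorem 2. ∎
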